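\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pa}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\begin{document}
\title{Metric rigidity of generic minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a generic minimal submanifold of dimension at least three is determined, among minimal immersions, by its induced metric. This holds in every codimension and in every real-analytic ambient manifold. In space forms the exceptions satisfy a nontrivial polynomial equation on a finite jet.
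\end{abstract}
\maketitle

\section{Introduction}

Let $Y$, $Y'$ be real-analytic Riemannian manifolds and let $f\colon M\to Y$ be a minimal immersion of an $n$-dimensional manifold. A \emph{partner} of $f$ is a minimal immersion $g\colon U\to Y'$, defined on a nonempty connected open subset of the interior of $M$, which induces the same metric as $f$. If $\psi$ is a totally geodesic isometric immersion of an open subset of $Y$ into $Y'$, then $\psi\circ f$ is a partner. We call a partner \emph{trivial} if it has this form on some nonempty open set, and we call $f$ \emph{rigid relative to $Y'$} if all its partners in $Y'$ are trivial. When $Y$ and $Y'$ are simply connected space forms $Y_c^N$ and $Y_c^{N'}$ of the same curvature $c$, a trivial partner is congruent to $f$ on all of $U$, by analytic continuation. We are then asking the classical question of \emph{minimal rigidity}; see \cite{CO} and the introduction of \cite{Vl}.

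For complex submanifolds the corresponding question has long been settled. Calabi \cite{Ca1} proved that holomorphic isometric immersions into a complex space form are unique up to congruence, in any codimension. Green \cite{Gr} extended this to generic holomorphic maps into any real-analytic K\"ahler manifold. Minimal surfaces behave differently because of the associated family; their partners in Euclidean spaces were also described by Calabi \cite{Ca2}.

In dimension $n\geq3$ both behaviours occur. Barbosa, Dajczer and Jorge \cite{BDJ} showed that a minimal hypersurface of a space form with three nonzero principal curvatures at some point is minimally rigid, whatever the codimension of the partner. Nontrivial partners exist for many minimal immersions of round spheres (do Carmo and Wallach \cite{DW}), for minimal real K\"ahler submanifolds (Dajczer and Gromoll \cite{DG}), and for the examples of Dajczer and Vlachos \cite{DV}. Explicit families of both kinds were recently given by Zhang \cite{Zh}.

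The general rigidity theorems of Allendoerfer \cite{Al} and of Berger, Bryant and Griffiths \cite{BBG} rest on the Gauss equation and need the codimension to be bounded in terms of $n$. That equation alone cannot decide the matter. In codimension at least $n(n+1)/2-1$, a generic trace-free second fundamental form has a positive definite Gram tensor, and adding a small harmonic quartic to this tensor does not change the curvature. To our knowledge, it has remained open whether generic minimal submanifolds are minimally rigid in arbitrary codimension, even in Euclidean space.

We answer this question affirmatively, and obtain the counterpart of Green's theorem for minimal submanifolds. For a compact manifold $M$, let $\mathcal M(M,Y)$ be the space of smooth minimal immersions $M\to Y$. With the $C^\infty$ topology it is a Baire space.

\begin{theorem}\label{main}
Let $Y,Y'$ be real-analytic Riemannian manifolds, let $3\le n<\dim Y$, and let $M$ be a compact connected $n$-manifold with nonempty boundary. Then the immersions which are rigid relative to $Y'$ form a residual subset of $\mathcal M(M,Y)$.
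\end{theorem}

Nothing is assumed about $\dim Y'$, and countably many targets can be treated at once. In particular, no piece of a generic minimal submanifold of $Y$ is isometric to a minimal submanifold of $Y'$, unless a piece of $Y$ is totally geodesic in $Y'$.

For space forms the genericity condition is algebraic and of finite order. We use the chart of $Y_c^N$ with metric $|dy|^2/(1+c|y|^2/4)^2$. The $k$-jets of minimal graphs in this chart form a manifold $\mathcal E^k$, whose coordinates are the base point and the Taylor coefficients of the Cauchy data (see Section \ref{notation}).

\begin{theorem}\label{forms}
Let $c\in\{-1,0,1\}$ and $3\le n<N\le N'$. There are an integer $k$ and a nonzero polynomial $P$ on $\mathcal E^k$, with rational coefficients, such that the following holds. If $M$ is connected and a minimal immersion $f\colon M\to Y^N_c$ is, near one point, a graph whose $k$-jet satisfies $P\ne0$, then $f$ is rigid relative to $Y^{N'}_c$.
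\end{theorem}

Thus a minimal graph whose jet at one point has algebraically independent coordinates is minimally rigid in all codimensions simultaneously. Both theorems are false for $n=2$. Our proof gives no bound for $k$, and we do not know whether one polynomial serves for all $N'$.

The proof passes through a linear problem. If a generic $f$ has a partner $g$, then every infinitesimal minimal variation of $f$ is matched by one of $g$. This principle underlies Connelly's theorem \cite{Co} on generic bar frameworks, and we express it in the differential algebra of Kolchin \cite{Ko} and Johnson \cite{Jo}. The main step is to show that the variation of $g$ can be taken to depend \emph{pointwise} on that of $f$. This uses the positivity of the metric of $Y'$, through the iterated Bochner formula, and the hypothesis $n\ge3$. A comparison of highest order terms, of the kind used to classify generalized symmetries \cite{AT}, then shows that the resulting bundle map is parallel and isometric.

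Section \ref{notation} sets up the algebraic framework. The main step occupies Sections \ref{top} and \ref{split}, and Section \ref{criterion} turns it into a criterion for a partner to be trivial. We prove Theorem \ref{main} in Section \ref{generic} and Theorem \ref{forms} in Section \ref{spaceform}. Section \ref{examples} shows by examples that the hypotheses are needed.

\section{Notation, jets and differentials}\label{notation}

\subsection{Minimal graphs}
Fix analytic coordinate domains $W\subset\R^N$ of $Y$ and $W'\subset \R^{N'}$ of $Y'$, and write the coordinates on $W$ as $(x,u)\in\R^n\times\R^{N-n}$, where $n<N$. A \emph{pair} consists of a minimal graph $f(x)=(x,u(x))$ in $W$ over a connected open set $U\subset\R^n$, and a partner $g\colon U\to W'$. Both maps are analytic \cite{Mo}.

Let $\gamma$ be the induced metric, which we always compute from $f$, and let $\Delta=\gamma^{ij}\pa_i\pa_j+b^l\pa_l$ be its Laplacian. If $\Gamma,\Gamma'$ are the Christoffel symbols of $Y,Y'$, minimality means that
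\begin{equation}\label{harm}
\Delta f=-\gamma^{ij}\Gamma(\pa_if,\pa_jf),\qquad \Delta g=-\gamma^{ij}\Gamma'(\pa_ig,\pa_jg).
\end{equation}
The first $n$ components of the first equation express $b^l$ through the $1$-jet of $f$. The others then become the minimal surface system, which expresses $\gamma^{ij}\pa_i\pa_ju$ through that $1$-jet.

We call the derivatives $\pa^\alpha u^a$ with $\alpha_n\le1$, including $u^a$ itself, the \emph{Cauchy variables}. Since $\gamma^{nn}>0$, every derivative of $u$ is a function of $x$ and of the Cauchy variables of the same or lower order. Let $\mathcal E^k$ be the product of $W$ with a vector space, with coordinates $x$ and the Cauchy variables of order at most $k$. By the Cauchy--Kovalevskaya theorem, each of its points is the $k$-jet of a minimal graph, which can locally be chosen to depend analytically on that point.

\subsection{The field of a family of pairs}
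Let $\mathcal O$ be the $\Q$-algebra of functions on $W\times W'$ generated by the coordinates, by the coefficients of the two metrics and of their inverses, and by all partial derivatives of these. Let $\mathcal P$ be the polynomial ring over $\mathcal O$ in the Cauchy variables and the derivatives of $g$ of positive order. This ring is countable. Each $P\in\mathcal P$ yields an analytic function $P(f,g)$ on the domain of a pair.

For a single pair, let $K$ be the field of meromorphic functions generated by the $P(f,g)$. This is all that Theorem \ref{main} requires. For Theorem \ref{forms} we take, more generally, a set of pairs with an ultrafilter. We then let $K$ be the subfield generated by the $P(f,g)$ in the ultraproduct of the fields of meromorphic functions. An identity holds in $K$ exactly when it holds for almost all pairs, in the sense of the ultrafilter.

In both cases $\pa_1,\dots,\pa_n$ are commuting derivations of $K$, and we can do tensor calculus with components in $K$. Since all metrics are positive definite, any tensor $b$ with components in $K$ satisfies
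\begin{equation}\label{pos}
|b|^2=0\quad\Longrightarrow\quad b=0 .
\end{equation}

Write $y=(u,g)$. Let $K_k\subset K$ be the subfield generated by the image of $\mathcal O$ and the derivatives of $y$ of order at most $k$. For $k\ge1$, let $A_k$ be the $K_{k-1}$-linear span of $1$ and the derivatives of $y$ of order $k$. Then $K_{k-1}\subset A_k\subset K_k$ and $\pa_iK_{k-1}\subset A_k$.

\subsection{The linearized problem}
Let $\delta\colon K\to\Omega_{K/\Q}$ be the universal derivation. The rule $\pa_i(a\,\delta b)=(\pa_ia)\delta b+a\,\delta(\pa_ib)$ defines commuting operators on $\Omega_{K/\Q}$, see \cite{Jo}. For $a\in\mathcal O$ put $r_a=\delta a-\sum_w a_w\,\delta w$, where $w$ runs through the coordinates of $W\times W'$ and $a_w=\pa a/\pa w$. Let $\Omega$ be the quotient of $\Omega_{K/\Q}$ by the span of the $r_a$ and the $\delta x^i$. Since $\pa_ir_a=\sum_w(\pa_iw)\,r_{a_w}$, the operators $\pa_i$ act on $\Omega$. One may think of $\delta$ as a general first variation of the pair, with $x$ held fixed.

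Let $F_k\subset\Omega$ be the $K$-span of the components of $\delta\pa^\alpha y$ for $|\alpha|\le k$. Let $J_k\subset F_k$ be the span of the components of $\delta\pa^\alpha u$ for $|\alpha|\le k$. Both are zero for $k<0$. We have $\delta K_k\subset F_k$, $\pa_iF_k\subset F_{k+1}$, $\pa_iJ_k\subset J_{k+1}$ and $\Omega=\bigcup F_k$. We put $J=\bigcup J_k$.

The graded spaces $\gr F=\bigoplus F_k/F_{k-1}$ and $\gr J=\bigoplus J_k/J_{k-1}$ are modules over $K[\xi_1,\dots,\xi_n]$, where $\xi_i$ acts as $\pa_i$. The space $J_k$ is spanned by the differentials of the Cauchy variables of order at most $k$.

\begin{definition}
We say that $f$ is \emph{free in $K$} if the differentials of the Cauchy variables are linearly independent in $\Omega$.
\end{definition}

In that case $\gr J$ is a free module over $K[\xi_1,\dots,\xi_{n-1}]$, with basis given by the classes of the $\delta u^a$ and the $\delta\pa_nu^a$.

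\section{The highest derivatives of a pair}\label{top}

Here we show that, at high order, the variation of $g$ is determined by that of $f$ up to terms of lower order. Freeness is not needed yet.

\begin{lemma}\label{order}
We have $\Delta K_k\subset K_{k+1}$ for $k\ge0$, and $\Delta A_k\subset A_{k+1}$ for $k\ge2$.
\end{lemma}
\begin{proof}
By \eqref{harm}, the coefficients of $\Delta$ and the components of $\Delta x$ and $\Delta y$ lie in $K_1$. Let $z=\pa^\alpha y^a$ with $|\alpha|=k\ge1$. Then $\Delta z$ differs from $\pa^\alpha\Delta y^a\in A_{k+1}$ by a sum of products $(\pa^\beta c)\,z'$. Here $c\in K_1$, $1\le|\beta|\le k$, and $z'$ is a derivative of $y$ of order at most $k-|\beta|+2$. Both factors lie in $A_{k+1}$, and if $k\ge2$ at least one of them lies in $K_k$. Hence $\Delta z\in K_{k+1}$, and $\Delta z\in A_{k+1}$ if $k\ge2$.

The chain rule now gives the first claim. The second follows from
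$\Delta(cz)=c\Delta z+2\gamma^{ij}\pa_ic\,\pa_jz+z\Delta c$, applied with $c\in K_{k-1}$.
\end{proof}

Let $B_k=\nabla^{k-1}df$ and $B'_k=\nabla^{k-1}dg$, so that $B_2$ and $B_2'$ are the second fundamental forms. The connection coefficients involved lie in $A_2$. By induction, the components of $B_k$ and $B_k'$ lie in $A_k$.

\begin{lemma}\label{bochner}
For every $k\ge2$, the element $G_k=|B'_k|^2-|B_k|^2$ belongs to $A_k$.
\end{lemma}
\begin{proof}
The two immersions are minimal and induce the same scalar curvature, so the Gauss equation gives $G_2\in K_1$. Suppose that $G_k\in A_k$. We have
\[
\tfrac12\Delta G_k=G_{k+1}+\ip{B'_k}{\tr\nabla^2B'_k}-\ip{B_k}{\tr\nabla^2B_k},
\]
and the left side lies in $A_{k+1}$ by Lemma \ref{order}. A component of $\tr\nabla^2B_k$ is a sum of terms $\Delta b$, $c\,\pa_ib$ and $c'b$, where $b$ is a component of $B_k$, $c\in K_2$ and $c'\in A_3$. All these terms lie in $A_{k+1}$, and the same holds for $B'_k$. Since $A_{k+1}$ is a vector space over $K_k$, we obtain $G_{k+1}\in A_{k+1}$.
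\end{proof}

The next fact is standard in differential algebra \cite{Ko}. We include the short proof.

\begin{lemma}\label{affine}
For all large $k$ there are $t_1,\dots,t_m$, algebraically independent over $K_{k-1}$, such that $1,t_1,\dots,t_m$ span $A_k$ over $K_{k-1}$.
\end{lemma}
\begin{proof}
Order the symbols $\pa^\alpha y^a$, $|\alpha|\ge1$, lexicographically by $(|\alpha|,a,\alpha)$. Differentiation preserves this order. Call a symbol \emph{principal} if its value in $K$ is algebraic over the field generated by $K_0$ and the preceding symbols.

A principal symbol $z$ of order $r$ satisfies an equation $H=0$ with $H_z\neq0$ in $K$, where $H$ is a polynomial over $K_0$ in $z$ and its predecessors. Let $|\beta|\ge1$ and $k=r+|\beta|$. Applying $\pa^\beta$ gives $\sum_w H_w\,\pa^\beta w\in K_{k-1}$, where $w\le z$ runs through the symbols of order $r$. So $\pa^\beta z$ is an affine function, over $K_{k-1}$, of the preceding symbols of order $k$.

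By Dickson's lemma, every principal symbol is a derivative of one of finitely many principal symbols. For large $k$, the non-principal symbols of order $k$ therefore have the required properties.
\end{proof}

\begin{prop}\label{iso}
The natural map $J_k/J_{k-1}\to F_k/F_{k-1}$ is bijective for all large $k$.
\end{prop}
\begin{proof}
Take $k\geq 2$ as in Lemma \ref{affine}. Write $B_k=b_0+\sum t_jb_j$ and $B'_k=b'_0+\sum t_jb'_j$, where the tensors $b_j,b'_j$ have components in $K_{k-1}$. By Lemma \ref{bochner} the quadratic part of $G_k$ in $t$ vanishes. This means that $\ip{b_i}{b_j}=\ip{b'_i}{b'_j}$ for $i,j\ge1$. Consequently every derivation $\vartheta\colon K_k\to K$ which vanishes on $K_{k-1}$, applied componentwise, satisfies
\begin{equation}\label{isotropic}
|\vartheta B'_k|^2=|\vartheta B_k|^2 .
\end{equation}

Let $\theta$ be a $K$-linear form on $F_k$ which vanishes on $J_k+F_{k-1}$, and put $\vartheta=\theta\circ\delta$. This derivation kills $K_{k-1}$ and the derivatives of $u$ of order $k$. The field they generate contains the components of $B_k$ and of $B'_k-\pa^kg$, where $\pa^kg$ is the array of $k$-th partial derivatives of $g$. Thus $\vartheta B_k=0$ and $\vartheta B'_k=\vartheta\pa^kg$. By \eqref{isotropic} and \eqref{pos} we get $\vartheta\pa^kg=0$, so $\theta=0$.

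The map is therefore surjective for all large $k$. It follows that the nonnegative integers $\dim F_k-\dim J_k$ are eventually non-increasing. Hence they are eventually constant, and from then on the map is bijective.
\end{proof}

\section{Splitting the linearized problem}\label{split}

We now pass from high order to order zero. This is the only place where the hypothesis $n\ge3$ is used.

\begin{prop}\label{retract}
Let $n\ge3$ and let $f$ be free in $K$. Then there is a $K$-linear projection $\rho\colon\Omega\to J$ which commutes with $\pa_1,\dots,\pa_n$ and maps $F_0$ into $J_0$.
\end{prop}
\begin{proof}
For $j\in\mathbb Z$, let $\widehat F_j$ be the set of all $\omega\in\Omega$ such that $\pa^\alpha\omega\in F_{j+|\alpha|}$ whenever $|\alpha|$ is large enough. By the Leibniz rule this is a $K$-subspace. Also $F_j\subset\widehat F_j$ and $\pa_i\widehat F_j\subset\widehat F_{j+1}$. We claim that
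\begin{equation}\label{descent}
\widehat F_j=J_j+\widehat F_{j-1}\qquad\text{for all } j\in\mathbb Z.
\end{equation}

Let $\omega\in\widehat F_j$ and fix a large $r$. For $|\alpha|=r$, Proposition \ref{iso} identifies the class of $\pa^\alpha\omega$ in $F_{j+r}/F_{j+r-1}$ with an element $s_\alpha\in\gr J$ of degree $j+r$. Since derivatives commute, $\xi^\beta s_\alpha=\xi^\alpha s_\beta$. In particular
\[
\xi_2^r\,s_{(r,0,\dots,0)}=\xi_1^r\,s_{(0,r,0,\dots,0)} .
\]
The module $\gr J$ is free over $K[\xi_1,\dots,\xi_{n-1}]$, and $n-1\ge2$. Hence $s_{(r,0,\dots,0)}=\xi_1^rs$ for some $s\in\gr J$ of degree $j$, with $s=0$ if $j<0$. Multiplication by $\xi_1$ is injective, so $s_\alpha=\xi^\alpha s$ for all $\alpha$.

Let $\omega_0\in J_j$ represent $s$. Then $\pa^\alpha(\omega-\omega_0)\in F_{j-1+|\alpha|}$ for $|\alpha|=r$, and hence for $|\alpha|\ge r$. This proves \eqref{descent}.

For negative $j$, \eqref{descent} says that $\widehat F_{-1}=\widehat F_{-2}=\cdots$. Call this space $\mathcal T$. It is stable under each $\pa_i$, because $\pa_i\widehat F_{-2}\subset\widehat F_{-1}$. For $j\geq 0$, iterating \eqref{descent} gives $F_j\subset J_j+\mathcal T$.

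Finally, let $\omega\in J_j\setminus J_{j-1}$ with $j\ge0$. Then $\pa_1^r\omega$ has a nonzero class of degree $j+r$ in $\gr J$, and for large $r$ also in $\gr F$. Thus $\omega\notin\widehat F_{j-1}$, and so $\omega\notin\mathcal T$. We conclude that $\Omega=J\oplus\mathcal T$, and we let $\rho$ be the projection along $\mathcal T$.
\end{proof}

\section{An infinitesimal criterion for triviality}\label{criterion}

Let $E=K^N$ and $E'=K^{N'}$ be the spaces of vector fields along $f$ and $g$. They carry the inner products of $Y$ and $Y'$ and the covariant derivatives $\nabla_i$; on $E$, for instance, $\nabla_is=\pa_is+\Gamma(\pa_if,s)$. We write $s=s^\top+s^\perp$ for the tangential and normal parts of $s\in E$. The vectors $\pa_if$, together with the coordinate vectors $e_a=\pa/\pa u^a$, form a basis of $E$.

Let $R,R'$ be the curvature tensors of $Y,Y'$. For a linear map $\Phi\colon E\to E'$ and $j\geq0$, put
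\[
\Theta_j(v_1,\dots,v_{j+2})=(\nabla^jR')(\Phi v_1,\dots,\Phi v_{j+2})\circ\Phi-\Phi\circ(\nabla^jR)(v_1,\dots,v_{j+2}).
\]

\begin{theorem}\label{bundle}
Let $n\ge3$ and let $f$ be free in $K$. Then there is a $K$-linear map $\Phi\colon E\to E'$ such that
\begin{equation}\label{Phi}
\Phi\,\pa_if=\pa_ig,\qquad \nabla_i\Phi=0,\qquad \ip{\Phi v}{\Phi w}=\ip vw ,
\end{equation}
and $\Theta_j=0$ for all $j\ge0$.
\end{theorem}
\begin{proof}
Let $\rho$ be as in Proposition \ref{retract}. The map $\bar\delta=\rho\circ\delta\colon K\to J$ is a derivation. It kills $x$, commutes with the $\pa_i$, and obeys the chain rule on $\mathcal O$. Put
\[
V=\bar\delta f=\sum_a\delta u^a\,e_a,\qquad V'=\bar\delta g .
\]
The components of $V'$ lie in $J_0$, which has the basis $(\delta u^a)$. So there is a unique $\Phi$ with $\Phi\pa_if=\pa_ig$ and $\Phi V=V'$.

Define $Ds=\bar\delta s+\Gamma(V,s)\in J\otimes E$ for $s\in E$. Define $D$ likewise on $E'$ using $V'$, and extend it to tensors by the Leibniz rule. The coordinate computations that are valid for a one-parameter family of maps give
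\[
D\pa_if=\nabla_iV,\qquad D\nabla_is-\nabla_iDs=R(V,\pa_if)s,\qquad DT=\nabla_VT,
\]
where $T$ is any tensor field on $Y$ with components in $\mathcal O$. The same formulas hold along $g$.

Write $C_i=\nabla_i\Phi$ and $\Lambda=D\Phi$. Applying $D$ to $\Phi\pa_if=\pa_ig$, and commuting $D$ with $\nabla_i$ on $\Phi$, we find
\begin{equation}\label{two}
\Lambda\,\pa_if=C_iV,\qquad DC_i-\nabla_i\Lambda=\Theta_0(V,\pa_if).
\end{equation}
Below, $\equiv$ denotes equality of components modulo $J_0$. Both right sides in \eqref{two} are $\equiv0$. Moreover $\nabla_iV\equiv\sum_a(\delta\pa_iu^a)e_a$, and the $\delta\pa_iu^a$ are linearly independent modulo $J_0$.

\emph{Step 1: each $C_i$ vanishes on normal vectors.}
The tensor $h_{ij}=C_i\pa_jf$ equals $B_2'-\Phi B_2$, so it is symmetric and trace-free. Applying $D$ to $\gamma^{ij}C_i\pa_jf=0$ gives
\[
(\bar\delta\gamma^{ij})h_{ij}+\gamma^{ij}(DC_i)\pa_jf+\gamma^{ij}C_i\nabla_jV=0 .
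\]
Since $\bar\delta\gamma_{ij}=\ip{\nabla_iV}{\pa_jf}+\ip{\pa_if}{\nabla_jV}$, the first term is $-2\gamma^{ij}C_i(\nabla_jV)^\top$. The vector $\gamma^{ij}\nabla_i\pa_jf$ is tangent, because $f$ is minimal. Hence \eqref{two} gives, for the second term,
\[
\gamma^{ij}(DC_i)\pa_jf\equiv\gamma^{ij}\nabla_i(\Lambda\pa_jf)-\Lambda(\gamma^{ij}\nabla_i\pa_jf)\equiv\gamma^{ij}C_j\nabla_iV .
\]
Altogether, $\gamma^{ij}C_i(\nabla_jV)^\perp\equiv0$. Taking the coefficients of the $\delta\pa_ju^a$, we obtain $C_ie_a^\perp=0$ for all $i$ and $a$. The vectors $e_a^\perp$ span the normal space.

\emph{Step 2: $C_i=0$ and $\Lambda=0$.}
Let $\nu\in E$ be normal, so that $\ip{D\nu}{\pa_jf}=-\ip{\nu}{\nabla_jV}$. Applying $D$ to $C_i\nu=0$, and using Step 1 and \eqref{two}, we get
\begin{equation}\label{normal}
(\nabla_i\Lambda)\nu\equiv\gamma^{jl}\ip{\nu}{\nabla_jV}\,h_{il}.
\end{equation}
Suppose that the components of $\Lambda$ lie in $J_m$ with $m\ge1$, and let $\sigma$ be the class of $\Lambda$ modulo $J_{m-1}$. The right side of \eqref{normal} has components in $J_1$. So $\xi_1\sigma\nu=0$, and hence $\sigma\nu=0$. By \eqref{two}, $\sigma$ also kills tangent vectors, so $\sigma=0$.

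It follows that $\Lambda=\sum_a\delta u^a\,\Lambda_a$ for certain linear maps $\Lambda_a\colon E\to E'$. The coefficient of $\delta\pa_ju^a$ in \eqref{normal} now gives
\[
\ip{\nu}{e_a}\sum_l\gamma^{jl}h_{il}=\begin{cases}\Lambda_a\nu,& i=j,\\ 0,& i\ne j.\end{cases}
\]
As $h$ is trace-free, summing over $i=j$ yields $\Lambda_a\nu=0$. Choosing $\nu$ with $\ip{\nu}{e_a}\ne0$, we then get $h=0$. Together with Step 1 this shows that $C_i=0$, and then $\Lambda=0$ by \eqref{two}.

\emph{Step 3: the remaining identities.}
Let $T$ be a linear map from $E$ to a space of tensors, with $DT\equiv0$ and $T\pa_if=0$ for all $i$. Then $0=D(T\pa_1f)\equiv T\nabla_1V$. This gives $Te_a=0$ for all $a$, so $T=0$.

The form $q(v,w)=\ip{\Phi v}{\Phi w}-\ip vw$ satisfies $Dq=0$ and $q(\pa_if,\pa_jf)=0$. Applying $D$ to $q(\pa_if,\pa_if)=0$ gives $q(e_a,\pa_if)=0$. Thus $q(\cdot,\pa_if)=0$, and $q=0$ by the preceding remark.

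By Step 2 we have
\[
D\Theta_j=\Theta_{j+1}(V,\dots),\qquad \nabla_i\Theta_j=\Theta_{j+1}(\pa_if,\dots).
\]
In particular $D\Theta_0\equiv0$. Also $\Theta_0(\pa_jf,\pa_if)=[\nabla_j,\nabla_i]\Phi=0$, and $\Theta_0(e_a,\pa_if)=0$ by \eqref{two}. The same remark gives $\Theta_0=0$. The two displayed formulas show that $\Theta_j=0$ implies $\Theta_{j+1}=0$.
\end{proof}

To integrate $\Phi$ we use the following theorem of \'E.~Cartan (see \cite[Theorem 4.2.1]{Go}). Let $\Pi$ be a subspace of a tangent space of a Riemannian manifold. Suppose that its parallel translates $\Pi_t$ along all short geodesics tangent to $\Pi$ satisfy $R(\Pi_t,\Pi_t)\Pi_t\subset\Pi_t$. Then $\Pi$ is a tangent space of a totally geodesic submanifold.

\begin{lemma}\label{integrate}
Let $(f,g)$ be a pair. Suppose that on some ball there is an analytic bundle map $\Phi\colon f^*TY\to g^*TY'$ which satisfies \eqref{Phi} and $\Theta_j=0$ for all $j$. Then $g$ is a trivial partner.
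\end{lemma}
\begin{proof}
Let $x_0$ be the centre of the ball. Regard the graph $\Pi$ of $\Phi(x_0)$ as a subspace of a tangent space of $Y\times Y'$. Since $\Theta_j=0$, the curvature tensor of the product and all its covariant derivatives map tuples of vectors in $\Pi$ into $\Pi$. By analyticity, the hypothesis of Cartan's theorem holds.

The resulting totally geodesic submanifold is locally the graph of a map $\psi$. Parallel transport in a product acts factorwise, so $d\psi$ is parallel. It is isometric at $f(x_0)$, and hence $\psi$ is a totally geodesic isometric immersion.

Along each ray from $x_0$, the first two equations in \eqref{Phi} form a system of ordinary differential equations for $(g,\Phi)$. The couple $(\psi\circ f,d\psi\circ f)$ solves this system with the same initial value. Thus $g=\psi\circ f$ near $x_0$.
\end{proof}

\section{Genericity of rigidity in analytic manifolds}\label{generic}

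It remains to show that freeness is generic. The elements of $\mathcal P$ of order at most $k$ are analytic functions on the product of $\mathcal E^k$ with the space of Taylor coefficients of $g$ up to order $k$. For a finite tuple $\mathbf P$ of such functions, let $Z_{\mathbf P}$ be the manifold on which they vanish and have independent differentials. Let $\mathcal C_{k,\mathbf P}$ be the set of critical values of the projection $Z_{\mathbf P}\to\mathcal E^k$. By Sard's theorem, it is a countable union of compact sets of measure zero. There are only countably many choices of $(k,\mathbf P)$.

\begin{lemma}\label{sard}
Let $K$ be the field of a single pair $(f,g)$ on $U$. Suppose that, for a dense set of $x\in U$, the jets of $f$ at $x$ avoid all the sets $\mathcal C_{k,\mathbf P}$. Then $f$ is free in $K$.
\end{lemma}
\begin{proof}
For $P\in\mathcal P$ put $d'P=\sum_zP_z(f,g)\,dz\in\bigoplus_zK\,dz$, where $z$ runs through the jet coordinates other than $x$. Let $I$ be the span of those $d'P$ for which $P(f,g)=0$. The derivation $d'$ induces a linear map $\Omega\to(\bigoplus_z K\,dz)/I$ which sends $\delta z$ to $dz$.

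Suppose that $f$ is not free. Then some nonzero $\omega\in I$ involves only the differentials of Cauchy variables. Write $\omega=\sum c_j\,d'P_j$, where $P_j(f,g)=0$ and the $d'P_j$ are independent over $K$. Let $\mathbf P=(P_j)$, and let $k$ bound the orders of the $P_j$.

On a dense open subset of $U$, the $c_j$ are analytic, $\omega$ does not vanish, and the $d'P_j$ are pointwise independent. At a point $x$ of this subset, the $k$-jet of $(f,g)$ lies in $Z_{\mathbf P}$. The nonzero covector $\sum c_j(x)\,dP_j$ is pulled back from $\mathcal E^k$, and it annihilates the tangent space of $Z_{\mathbf P}$ at that jet. So the $k$-jet of $f$ at $x$ lies in $\mathcal C_{k,\mathbf P}$, contrary to the hypothesis.
\end{proof}

Let $M$ be as in Theorem \ref{main} and let $p$ be an interior point. Let $\mathcal M_{p,W}$ be the open set of those $f\in\mathcal M(M,Y)$ which near $p$ parametrize a graph in $W$. Let $\ev_k\colon\mathcal M_{p,W}\to\mathcal E^k$ send $f$ to the $k$-jet of that graph at $f(p)$. The next lemma combines the approximation argument of Lax \cite{La} and Malgrange \cite{Ma} with the implicit function theorem, as used by White \cite{Wh}.

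\begin{lemma}\label{open}
The continuous map $\ev_k$ is open.
\end{lemma}
\begin{proof}
Fix $f$ and let $L$ be its Jacobi operator on normal fields. It is formally self-adjoint and of Laplace type, so it has the unique continuation property \cite{Ar}. Fix $0<\mu<1$, and let $C_0^{2,\mu}$ be the space of $C^{2,\mu}$ normal fields which vanish on $\pa M$.

The space $L(C_0^{2,\mu})$ is the $L^2$-orthogonal complement in $C^{0,\mu}$ of the finite-dimensional Dirichlet kernel. An element of that kernel which is orthogonal to $L(C^\infty)$ has zero Cauchy data, by Green's formula, and so it vanishes. Hence $L(C_0^{2,\mu}+\Sigma)=C^{0,\mu}$ for some finite-dimensional space $\Sigma$ of smooth fields. By elliptic regularity, $L\colon C^\infty\to C^\infty$ is onto.

We claim that the $k$-jet at $p$ of any local Jacobi field is the $k$-jet of a smooth Jacobi field on $M$. Let $\tau$ be a linear form on $k$-jets at $p$ which kills all smooth Jacobi fields on $M$. By the open mapping theorem, $\tau=\ell\circ L$ for a continuous form $\ell$ on $C^\infty$. Attach a collar to $M$ and extend $L$ to it. Then $\ell$ is a distribution supported in $M$ with $L\ell=\tau$. By unique continuation it is supported at $p$. So $\tau$ kills every local Jacobi field, which proves the claim. We enlarge $\Sigma$ by finitely many Jacobi fields which realize all these jets.

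For small $X\in C_0^{2,\mu}+\Sigma$, the minimality of $\exp_fX$ is an equation whose linearization at $0$ is the surjective operator $L$. Its solutions form a finite-dimensional manifold, and the Jacobi fields in $\Sigma$ are tangent to this manifold. By Schauder theory, it is a smooth family of smooth immersions. We compose its members with the flows of $n$ vector fields which are supported near $p$ and span $T_pM$.

The derivative of $\ev_k$ along a variation depends only on the $k$-jet at $p$ of its normal part and on the value at $p$ of its tangential part. Every tangent vector to $\mathcal E^k$ comes from a variation through local minimal graphs, whose normal part is a local Jacobi field. So $\ev_k$ restricted to our family is a submersion at $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose countable analytic atlases of $Y$ and $Y'$, the first one closed under permutations of the coordinates. Choose also a countable dense set of interior points $p$ of $M$. By Lemma \ref{open}, for each choice of $p,W,W',k,\mathbf P$, the set $\ev_k^{-1}(\mathcal C_{k,\mathbf P})$ is meager in $\mathcal M(M,Y)$.

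Let $f$ lie outside all these sets and let $g$ be a partner of $f$. After shrinking the domain of $g$, we may regard $(f,g)$ as a pair in two of the charts. By Lemma \ref{sard}, $f$ is free in the field $K$ of this pair. The map $\Phi$ of Theorem \ref{bundle} has meromorphic entries, so it is analytic on some ball. By Lemma \ref{integrate}, $g$ is trivial.
\end{proof}

\section{The space form case}\label{spaceform}

\begin{proof}[Proof of Theorem \ref{forms}]
We use the charts from the introduction for both space forms. Then $\mathcal O$ consists of rational functions over $\Q$, so the elements $r_a$ are already zero in $\Omega_{K/\Q}$.

Let $S$ be the set of all pairs $(f,g)$ in which $g$ is a nontrivial partner. For a nonzero polynomial $P$ over $\Q$ in $x$ and the Cauchy variables, let $S_P\subset S$ consist of the pairs for which $P(f)$ is not identically zero. We claim that some $S_P$ is empty.

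Suppose not. By analyticity $S_P\cap S_{P'}=S_{PP'}$, so some ultrafilter on $S$ contains every $S_P$. In the corresponding field $K$, the $x^i$ and the Cauchy variables are algebraically independent over $\Q$. Since the characteristic is zero, their differentials are linearly independent in $\Omega_{K/\Q}$. Thus $f$ is free in $K$, and Theorem \ref{bundle} applies.

The finitely many identities \eqref{Phi} then hold, with a meromorphic $\Phi$, for almost all pairs, and hence for at least one pair in $S$. The two ambient spaces have the same constant curvature, so $\Theta_j=0$ for every isometric $\Phi$. By Lemma \ref{integrate} the partner in this pair is trivial. This contradiction proves the claim.

Take $P$ with $S_P=\emptyset$, and let $f$ be as in the theorem. Since $f$ is analytic and $M$ is connected, $f$ is a graph with $P\ne0$ near every point of a dense open subset of $M$. A nontrivial partner of $f$ would therefore restrict to an element of $S_P$. So there is none.
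\end{proof}

Combining this with Lemma \ref{open}, we see that for $M$ as in Theorem \ref{main}, the immersions which are rigid relative to $Y_c^{N'}$ contain an open dense subset of $\mathcal M(M,Y_c^N)$.

\section{Examples}\label{examples}

\begin{example}
Let $f$ be a simply connected nonplanar minimal surface in $\R^3$. Its associated surfaces $f_\theta$ are nontrivial partners for $\theta\notin\pi\mathbb Z$. So both theorems fail for $n=2$. The products $f_\theta\times\mathrm{id}_{\R^{n-2}}$ show that a genericity assumption is needed for every $n\ge3$.
\end{example}

\begin{example}
Let $f\colon M\to\R^N$ be any minimal immersion and let $v$ be a local harmonic function for the induced metric. The map $(f,v,v)$ into the Lorentzian space $\R^N\times\R^{1,1}$ induces the same metric and has zero mean curvature. It is an affine image of $f$ only for $v$ in a finite-dimensional space. So the results do not extend to indefinite targets, for which \eqref{pos} fails.
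\end{example}

\end{document}
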